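\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\fa}{\mathfrak A}
\newcommand{\fb}{\mathfrak B}
\newcommand{\fx}{\mathfrak X}
\newcommand{\lin}{\mathfrak L}
\newcommand{\cl}{\mathcal C}
\newcommand{\ind}{\mathrel{\perp}}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\csp}{CSP}

\title{Datalog and Stable Model-Complete Cores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The bounded width theorem says that the constraint satisfaction problem of a finite structure is solved by a Datalog program unless the structure can express linear equations modulo a prime. For $\omega$-categorical structures this fails, already for first-order reducts of $(\mathbb Q;<)$. We prove that it holds for every \emph{stable} $\omega$-categorical structure with a finite relational signature. In particular, each such CSP is either in Datalog or not definable in fixed-point logic with counting. No homogeneity, finite boundedness, or Ramsey assumption is needed. We also prove that a stable $\omega$-categorical structure has an NP-hard CSP unless its model-complete core is $\omega$-stable.
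\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\fb$ be a structure with a finite relational signature. The \emph{constraint satisfaction problem} $\csp(\fb)$ asks whether a given finite structure has a homomorphism to $\fb$. The most basic algorithm for this problem keeps track of the possible values of all sets of at most $k$ variables, propagates this information, and rejects if it finds a contradiction. If the algorithm is correct for some $k$, then $\fb$ has \emph{bounded width}. For finite structures, and more generally for $\omega$-categorical ones, this is the same as saying that $\csp(\fb)$ is solved by a Datalog program~\cite{FV,BD}.

The standard examples of unbounded width are the structures
\[
\lin_p:=\big(\mathbb Z_p;\ \{(x,y,z): x+y=z\},\ \{1\}\big)\qquad(p\text{ prime}),
\]
whose CSPs encode systems of linear equations. These problems are not even definable in fixed-point logic with counting~\cite{ABD}. Feder and Vardi~\cite{FV}, and in algebraic form Larose and Z\'adori~\cite{LZ}, conjectured that they are the only obstruction. This was proved by Barto and Kozik~\cite{BK14} (see also Bulatov~\cite{Bul}): a finite structure has bounded width if and only if it does not pp-construct any $\lin_p$.

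The problem of determining the $\omega$-categorical structures of bounded width goes back to Bodirsky and Dalmau~\cite{BD}, and is open. It has been solved for first-order reducts of unary structures and for MMSNP~\cite{MNPW}, and for first-order reducts of several individual homogeneous structures, such as the Rado graph and the random tournament~\cite{MP}. The finite criterion is false in general. For example, the CSP of $(\mathbb Q;\ x>y\vee x>z)$ is definable in fixed-point logic, but is not in Datalog; see Bodirsky and Rydval~\cite{BR}. This example is built from a linear order, which suggests the following question.

\begin{question}\label{q:main}
Does the bounded width theorem hold for all $\omega$-categorical structures without the order property, i.e., for all stable ones?
\end{question}

This class is far from tame computationally. Bodirsky, Bradley-Williams, Hrushovski, and Spiess~\cite{BBHS} recently showed that it gives rise to $2^{\aleph_0}$ different CSPs, among them undecidable ones and decidable ones outside NP. Complexity classifications are available for small subclasses, such as monadically stable structures~\cite{Bodor} and first-order reducts of Johnson graphs~\cite{BB}. As far as we know, the closest earlier result on Question~\ref{q:main} is the one for unary structures~\cite{MNPW}, which have Morley rank at most one.

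\subsection*{Contributions}
We answer Question~\ref{q:main} positively.

\begin{theorem}\label{thm:main}
Let $\fb$ be a stable $\omega$-categorical structure with a finite relational signature. The following are equivalent.
\begin{enumerate}
\item $\csp(\fb)$ is in Datalog.
\item $\csp(\fb)$ is definable in fixed-point logic.
\item $\csp(\fb)$ is definable in fixed-point logic with counting.
\item There is no prime $p$ such that $\fb$ pp-constructs $\lin_p$.
\end{enumerate}
\end{theorem}

Our starting point is the idea of Bodirsky, Bodor, and Marimon~\cite{BBM} that model-theoretic tameness, and stability in particular, passes from a structure to its model-complete core. In a model-complete core every complete type is primitively positively definable. In a stable structure, independent realisations of stationary types form a complete type. So in a stable core, polymorphisms preserve independence, and forking can be used in universal-algebraic arguments.

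We first use this to restrict the geometry of the core. Lachlan~\cite{Lac74} conjectured that stable $\omega$-categorical structures are $\omega$-stable. Hrushovski refuted this, and his construction is the source of the examples in~\cite{BBHS}. We show that the conjecture is true for model-complete cores with a pseudo-Siggers polymorphism (Theorem~\ref{thm:omega}). Under condition~(4), the core even lies in \emph{Lachlan's class} (Corollary~\ref{cor:lachlan}).

We then develop a theory of absorption for cores in Lachlan's class. Its finite model is due to Barto and Kozik~\cite{BK12} and to Zhuk~\cite{Zhuk}; we also borrow the essential relations of Barto and Kazda~\cite{BKaz}, and a criterion for abelianness from~\cite{BBBKZ}. The finite proofs name all elements by constants, and we use independent realisations of types instead. This requires a binary polymorphism that behaves like an injection, generalising the one found by Bodirsky and K\'ara~\cite{BKara} for reducts of equality. Finally, we solve a locally consistent instance by alternately shrinking the domains of its variables and adding parameters that lower their Morley rank.

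\section{Preliminaries}

All structures are relational and at most countable. Finite structures count as stable and $\omega$-categorical. We write $[n]$ for $\{1,\dots,n\}$, and apply operations to tuples componentwise.

\subsection{Cores and polymorphisms}
An $\omega$-categorical structure $\fa$ is a \emph{model-complete core} if its endomorphisms are elementary. In that case every orbit of tuples is primitively positively (pp) definable, and hence preserved by all polymorphisms. Every $\omega$-categorical structure is homomorphically equivalent to an $\omega$-categorical model-complete core, which is unique up to isomorphism~\cite{Cores}.

\begin{fact}[{\cite[Theorem 3.1]{BBM}}]\label{f:core}
The model-complete core of a stable $\omega$-categorical structure is stable.
\end{fact}

A structure $\fa$ \emph{pp-constructs} $\fb$ if $\fb$ is homomorphically equivalent to a structure on some $A^m$ whose relations are pp-definable in $\fa$.

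\begin{fact}[\cite{BOP}]\label{f:pp}
Pp-constructibility is transitive. An $\omega$-categorical model-complete core pp-constructs its expansions by finitely many constants. An $\omega$-categorical structure pp-constructs a finite structure if and only if there is a uniformly continuous minor-preserving map from the polymorphisms of the former to those of the latter.
\end{fact}

The \emph{diagonal} of a polymorphism $f$ is the map $x\mapsto f(x,\dots,x)$. In a model-complete core it is elementary, so it acts on imaginaries. For $C\subseteq A^{\rm eq}$, we say that $f$ is \emph{over $C$} if its diagonal fixes $C$ pointwise.

Let $\mu:=(1,2,1,3,2,3)$ and $\mu':=(2,1,3,1,3,2)$, so that $\mu(j)\ne\mu'(j)$ for all $j\in[6]$. For a $6$-ary operation $s$ put $s^\mu(x_1,x_2,x_3):=s(x_{\mu(1)},\dots,x_{\mu(6)})$, and similarly for $\mu'$. A polymorphism $s$ of a model-complete core is \emph{pseudo-Siggers} if the families
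\[
(s^\mu(\bar x))_{\bar x\in A^3}\qquad\text{and}\qquad(s^{\mu'}(\bar x))_{\bar x\in A^3}
\]
have the same type. Both families contain the diagonal of $s$ at the same indices. So if $s$ is over $C$, then they have the same type over $C$.

\begin{fact}[\cite{BP}]\label{f:siggers}
An $\omega$-categorical model-complete core without a pseudo-Siggers polymorphism pp-constructs every finite structure.
\end{fact}

\subsection{Datalog}
We say that a CSP is \emph{in Datalog} if a Datalog program defines its complement. A \emph{$k$-strategy} from a finite structure $\fx$ to $\fb$ is a non-empty family of partial homomorphisms with domains of size at most $k$, closed under restrictions, such that each member extends within the family to every larger set of size at most $k$.

\begin{fact}[\cite{BD}]\label{f:datalog}
Let $\fb$ be $\omega$-categorical with a finite signature. Then $\csp(\fb)$ is in Datalog if and only if there is a $k$ such that every finite structure with a $k$-strategy to $\fb$ has a homomorphism to $\fb$.
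\end{fact}

\begin{fact}[\cite{ABD}; see \cite{BR} for infinite structures]\label{f:fpc}
If a structure $\fb$ with a finite signature pp-constructs some $\lin_p$, then $\csp(\fb)$ is not definable in fixed-point logic with counting.
\end{fact}

\subsection{Stability}
We use forking and canonical bases as in~\cite{Pillay}, and always take algebraic closures in $\fa^{\rm eq}$. A \emph{pseudoplane} is a non-empty incidence structure in which each line has infinitely many points, two distinct lines have finitely many common points, and the duals of both statements hold.

\begin{fact}[\cite{Lac74}]\label{f:pseudoplane}
A stable $\omega$-categorical structure which is not $\omega$-stable interprets a pseudoplane with parameters.
\end{fact}

We call $C\subseteq A^{\rm eq}$ \emph{closed} if it is the algebraic closure of a finite set, and write $\Gamma_C$ for its pointwise stabiliser in $\Aut(\fa)$. \emph{Rank} means Morley rank.

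\begin{fact}[\cite{CHL}; see also \cite{Pillay}]\label{f:chl}
Let $\fa$ be $\omega$-stable and $\omega$-categorical, and let $C$ be closed.
\begin{enumerate}
\item Rank is finite and additive. Each sort has finitely many types over $C$. They are stationary, and their sets of realisations are the orbits of $\Gamma_C$. Elementary bijections between closed sets extend to automorphisms.
\item Any two closed sets are independent over their intersection.
\item If $a\notin C$, then $\acl(Ca)$ contains an element of rank one over $C$.
\item Every finite subset of $A$ lies in a finite $F\subseteq A$ such that any two tuples from $F$ with the same type over $C$ are conjugate under the setwise stabiliser of $F$ in $\Gamma_C$.
\end{enumerate}
\end{fact}

We identify a type over $C$ with its set of realisations. \emph{Lachlan's class} consists of the $\omega$-stable $\omega$-categorical structures in which every strictly minimal set that is interpretable with parameters is a pure set; see~\cite[Section 5]{BBM}.

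\begin{fact}\label{f:trivial}
An $\omega$-stable $\omega$-categorical structure outside Lachlan's class interprets an infinite abelian group with parameters (\cite{CHL}, \cite[Chapter 5]{Pillay}). In Lachlan's class, forking is \emph{totally trivial}~\cite{Goode}: if $a$ is independent from $b$ over $C$ and from $b'$ over $C$, then it is independent from $bb'$ over $C$.
\end{fact}

\section{Cores that do not express linear equations}

In this section $\fa$ is a stable $\omega$-categorical model-complete core.

\subsection{Pseudoplanes}

\begin{lemma}\label{l:grid}
Let $I$ be infinite, and let $F$ be a function on $I^n$ which takes at most $t$ values whenever all coordinates but one are fixed. Then $F$ has the same value on two tuples that differ in every coordinate.
\end{lemma}

\begin{proof}
Replace $I$ by a finite subset of size $N>nt$, and put $S_n:=I^n$. Let $S_{j-1}$ consist of those $u\in S_j$ for which some $u'\in S_j$ with $F(u')=F(u)$ differs from $u$ exactly in coordinate $j$. Then $|S_j\setminus S_{j-1}|\le tN^{n-1}$, so $S_0\neq\emptyset$. Starting in $S_0$, we can change the coordinates $1,\dots,n$ in turn without changing the value of $F$.
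\end{proof}

\begin{theorem}\label{thm:omega}
If $\fa$ has a pseudo-Siggers polymorphism, then $\fa$ is $\omega$-stable.
\end{theorem}

\begin{proof}
Otherwise $\fa$ interprets a pseudoplane over a finite tuple. After composing with an automorphism, we may assume that the pseudo-Siggers polymorphism $s$ is over this tuple, and we name the tuple by constants. By $\omega$-categoricity, there is a $t$ such that distinct lines have at most $t$ common points.

Choose a sequence $z_0,z_1,\dots$ of alternating points and lines with $z_{i+1}$ incident to $z_i$ and not algebraic over it. The number of points and lines in $\acl(z_i)$ is bounded, so $z_i\notin\acl(z_{i+1})$ for some $i$. Thus there are an incident point and line, neither algebraic over the other. Represent them by tuples $\bar p$ and $\bar l$ from $A$, each chosen independently from the rest over the element it represents. Then the point is not algebraic over $\bar l$, and the line is not algebraic over $\bar p$.

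Take a sequence $(\bar p_i)_{i\in\mathbb N}$ of realisations of $\tp(\bar p/\bar l)$ which is indiscernible and represents distinct points. Take also a $\bar p$-indiscernible sequence $\bar l,\bar m,\dots$ which represents distinct lines. By stability both are indiscernible sets. Choose $\bar m_i$ with $\tp(\bar p_i,\bar l,\bar m_i)=\tp(\bar p,\bar l,\bar m)$. For $u\in\mathbb N^6$, let $F(u)$ be the point represented by $s(\bar p_{u_1},\dots,\bar p_{u_6})$. Since $s$ preserves $\tp(\bar p_0,\bar p_1)$,
\begin{equation}\label{e:distinct}
F(u)\neq F(u')\quad\text{whenever $u$ and $u'$ differ in every coordinate.}
\end{equation}

Call $J\subseteq[6]$ \emph{large at $u$} if $F$ takes more than $t$ values on the tuples that agree with $u$ outside $J$. We claim that $J$ and its complement are not both large at $u$. Let $L_J$ be the line represented by the value of $s$ at the arguments $\bar l$ for $j\in J$ and $\bar m_{u_j}$ for $j\notin J$. If $u'$ agrees with $u$ outside $J$, then $F(u')$ lies on $L_J$ and on $L_{[6]}$, because $s$ preserves $\tp(\bar p,\bar l)$. So if $J$ is large, then $L_J=L_{[6]}$. But $L_J\ne L_{[6]\setminus J}$, because $s$ preserves $\tp(\bar l,\bar m)=\tp(\bar m,\bar l)$. This proves the claim.

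Let $I_j$ be the set of $i$ such that $F$ takes at most $t$ values on $\{u:u_j=i\}$. Suppose that all $I_j$ are finite. By the claim, no singleton is large at a tuple with entries outside $\bigcup_jI_j$. Then Lemma~\ref{l:grid} contradicts~\eqref{e:distinct}. So some $I_j$ is infinite. On $I_j^3$, the function $F^\mu$ takes at most $t$ values whenever coordinate $\mu(j)$ is fixed. The same holds for $F^{\mu'}$ and $\mu'(j)$. As $s$ is pseudo-Siggers, $F^\mu$ and $F^{\mu'}$ have the same kernel. Since $\mu(j)\ne\mu'(j)$, Lemma~\ref{l:grid} applies to $F^\mu$, and this again contradicts~\eqref{e:distinct}.
\end{proof}

\subsection{Groups}
For the next three results, let $\fa$ be $\omega$-stable.

\begin{lemma}\label{l:types}
Let $C$ be closed. Every type over $C$ of a tuple from $A$ is pp-definable with parameters. A polymorphism preserves all these types if and only if it is over $C$.
\end{lemma}

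\begin{proof}
Consider $q=\tp(\bar a/C)$. We may lengthen $\bar a$ so that $C\subseteq\acl(\bar a)$. Then the canonical base $c$ of $q$ satisfies $\acl(c)=C$, and $\tp(\bar a/c)$ implies $q$. Let $\bar b$ be a tuple from $A$ with $c=h(\bar b)$ for a $\emptyset$-definable function $h$. Let $\bar d$ be a finite Morley sequence in $q$, independent from $\bar a\bar b$ over $C$, and so long that $c=h'(\bar d)$ for a $\emptyset$-definable $h'$. Then $q$ is defined by
\[
\exists\bar y\,\big(\tp(\bar y,\bar b)=\tp(\bar d,\bar b)\ \wedge\ \tp(\bar x,\bar y)=\tp(\bar a,\bar d)\big).
\]
Indeed, the first conjunct gives $h'(\bar y)=c$, and then the second gives $\tp(\bar x/c)=\tp(\bar a/c)$. Conversely, for $\bar x\in q$ any Morley sequence of the same length that is independent from $\bar x\bar b$ is a witness.

The formula still implies $q$ if its parameter $\bar b$ is replaced by the image of $\bar b$ under an elementary map fixing $c$. So polymorphisms over $C$ preserve $q$. Conversely, an elementary map that preserves all types over $C$ fixes $C$.
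\end{proof}

Given $a,b\in A^m$, an $n$-ary operation $f$, and $J\subseteq[n]$, write $f[J]$ for the value of $f$ at the arguments $b$ for $j\in J$ and $a$ for $j\notin J$.

\begin{lemma}\label{l:criterion}
Let $C$ be closed, let $a,b\in A^m$, and let $\varphi$ be a map from $A^m$ to a vector space over $\mathbb Z_p$ with $\varphi(a)\ne\varphi(b)$. Suppose that for every polymorphism $f$ over $C$, the function $J\mapsto\varphi(f[J])-\varphi(f[\emptyset])$ is additive on disjoint sets. Then $\fa$ pp-constructs $\lin_p$.
\end{lemma}

\begin{proof}
Expand $\fa$ by all types over $C$ and by constants for the entries of $a$ and $b$. Take a linear functional $\lambda$ with $\lambda(\varphi(b)-\varphi(a))=1$. Send each polymorphism $f$ of the expansion to
\[
(x_1,\dots,x_n)\mapsto\sum_j\lambda\big(\varphi(f[\{j\}])-\varphi(a)\big)\,x_j .
\]
By additivity, the coefficients sum to $1$ and the assignment preserves minors. It depends only on the restriction of $f$ to a fixed finite set. So the expansion pp-constructs $\lin_p$. The construction uses finitely many relations, and we conclude by Lemma~\ref{l:types} and Fact~\ref{f:pp}.
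\end{proof}

\begin{proposition}\label{p:group}
If $\fa$ interprets an infinite abelian group with parameters, then $\fa$ pp-constructs some $\lin_p$.
\end{proposition}

\begin{proof}
The group has finite exponent, so its subgroup $V$ of elements killed by $p$ is infinite for some prime $p$. Work over a closed set $C$ containing the parameters, and let $\varphi$ be the map from representing tuples onto $V$, extended by $0$. If $v,w$ are independent generic elements of $V$, then $v,w,v+w$ are pairwise independent and non-algebraic. Choose pairwise independent tuples representing them, and let $\Theta$ be the type of this triple over $C$. Let $a,b$ be independent realisations of the first projection of $\Theta$. The relation $R(x,y,x',y')$ defined by
\[
\exists z,z',u,u'\,\big(\Theta(x,z,u)\wedge\Theta(y,z,u')\wedge\Theta(x',z',u)\wedge\Theta(y',z',u')\big)
\]
implies $\varphi(y)-\varphi(x)=\varphi(y')-\varphi(x')$. By stationarity, each binary projection of $\Theta$ contains all independent pairs of the appropriate types. Choosing $z=z'$ independent from $ab$ shows that $R$ contains $(a,a,a,a)$ and $(a,b,a,b)$. Choosing $u=u'$ independent from $ab$ shows that it contains $(a,a,b,b)$. Hence $(f[\emptyset],f[J],f[J'],f[J\cup J'])\in R$ for disjoint $J,J'$ and all $f$ over $C$, and Lemma~\ref{l:criterion} applies.
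\end{proof}

\begin{corollary}\label{cor:lachlan}
A stable $\omega$-categorical model-complete core that pp-constructs no $\lin_p$ has a pseudo-Siggers polymorphism and lies in Lachlan's class.
\end{corollary}

\begin{proof}
Combine Fact~\ref{f:siggers}, Theorem~\ref{thm:omega}, Proposition~\ref{p:group}, and Fact~\ref{f:trivial}.
\end{proof}

\section{Polymorphisms of cores in Lachlan's class}\label{s:pol}

In Sections~\ref{s:pol}--\ref{s:consistency}, $\fa$ is a model-complete core in Lachlan's class which has a finite signature and pp-constructs no $\lin_p$. We write $r$ for the rank of $A$.

\subsection{Atoms}
An \emph{atom} is a closed set $\alpha\ne\acl(\emptyset)$ which is not the closure of the union of two proper closed subsets. As rank is finite, $\alpha$ has a largest proper closed subset $\alpha_*$, and every closed set is the closure of the atoms it contains. By Fact~\ref{f:chl}(3), $\alpha$ has rank one over $\alpha_*$.

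\begin{lemma}\label{l:atoms}
Let $B,B',C$ be closed.
\begin{enumerate}
\item An atom contained in $\acl(B\cup B')$ is contained in $B$ or in $B'$.
\item The number of atoms in $B$ is the rank of $B$. Every atom is contained in $\acl(a)$ for some $a\in A$, and so has rank at most $r$.
\item Tuples $a,b$ are dependent over $C$ if and only if $\acl(Ca)\cap\acl(Cb)$ contains an atom that is not contained in $C$. A minimal such atom has rank one over $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\alpha$ be the atom, and let $\alpha_0$ be the closure of $(\alpha\cap B)\cup(\alpha\cap B')$. By Fact~\ref{f:chl}(2) and total triviality, $\alpha$ is independent from $B\cup B'$ over $\alpha_0$. So $\alpha=\alpha_0$, and (1) follows. For (2), add the atoms of $B$ one at a time, smaller ones first. By (1), each raises the rank by exactly one. The second part of (2) follows from (1), and (3) follows from Fact~\ref{f:chl}(2).
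\end{proof}

We shall use two tools repeatedly. The first is \emph{compactness}. Let $\mathcal F$ be a topologically closed set of $n$-ary operations which is invariant under composition with $\Gamma_C$ from the left. Consider conditions on $f$, each of which depends only on the type over $C$ of finitely many values of $f$. If every finite set of them is satisfied in $\mathcal F$, then so is the whole set. This follows from K\H{o}nig's lemma, since $\Gamma_C$ is oligomorphic. The second tool is a random choice of conjugates.

\begin{lemma}\label{l:spread}
Let $C$ be closed, let $w$ be a finite tuple from $A^{\rm eq}$, and let $N\ge1$. There is a finitely supported random $g\in\Gamma_C$ with the following property. Whenever $u$ is a subtuple of $w$ and $v\notin\acl(Cu)$ is an entry of $w$, each value of $g(v)$ has probability at most $1/N$ conditional on the value of $g(u)$.
\end{lemma}

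\begin{proof}
Let $w$ be definable from a tuple $\bar a$ from $A$. For each pair $(u,v)$ as above, choose $N$ conjugates of $\bar a$ over $Cu$ which give distinct conjugates of $v$. Put $\bar a$ and all these conjugates into a set $F$ as in Fact~\ref{f:chl}(4). Let $g$ induce a uniformly random element of the finite group that the setwise stabiliser of $F$ induces on $F$. In this group, the orbit of $v$ under the stabiliser of $u$ has at least $N$ elements.
\end{proof}

\subsection{Clean polymorphisms}
The number of parameters that we add to an instance will grow with its size. The next definition ensures that each variable sees only boundedly many of them.

\begin{definition}
An operation $f$ \emph{creates} an atom $\alpha$ if there is a tuple $\bar x$ with $\alpha\subseteq\acl(f(\bar x))$ and $\alpha\not\subseteq\acl(\bar x)$. For closed $C$, let $\cl_C$ be the set of polymorphisms over $C$ that create no atom of $C$. We call them \emph{clean}.
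\end{definition}

By Lemma~\ref{l:atoms}(1), $\cl_C$ is a closed clone. It contains $\Gamma_C$, and $\cl_{C'}\subseteq\cl_C$ for $C\subseteq C'$. For each closed $B\subseteq C$ it preserves
\[
A_B:=\{a\in A:\acl(a)\cap C\subseteq B\}.
\]

\begin{lemma}\label{l:transfer}
Let $B\subseteq C$ be closed, and let $f$ be an $n$-ary polymorphism with diagonal $\iota$. There is an $n$-ary polymorphism $f'$ over $C$ such that
\begin{enumerate}
\item $f'$ creates no atom of $C$ that is not contained in $B$, and
\item for each finite $F\subseteq A$ there is a $g\in\Gamma_B$ such that $\big(B,(f'(\bar x))_{\bar x\in F^n}\big)$ has the same type as $\big(\iota(B),(f(g\bar x))_{\bar x\in F^n}\big)$.
\end{enumerate}
In particular, $\cl_C$ contains a pseudo-Siggers operation.
\end{lemma}

\begin{proof}
Fix a finite $F$, and write each atom $\alpha$ of $C$ as $\acl(v_\alpha)$. Apply Lemma~\ref{l:spread} over $B$ to a tuple listing $F$ and the $v_\alpha$. Suppose that $\bar x\in F^n$, $\alpha\not\subseteq B$, and $\alpha\not\subseteq\acl(\bar x)$. Then $v_\alpha\notin\acl(B\bar x)$. The set $\acl(f(g\bar x))$ is determined by $g\bar x$, and it has boundedly many elements in the sort of $v_\alpha$. So it contains $\iota(gv_\alpha)$ with probability $O(1/N)$. For large $N$, some $g\in\Gamma_B$ avoids all these finitely many events. Choose $\gamma\in\Aut(\fa)$ such that $\gamma\iota g$ fixes $C$ pointwise. Then $\bar x\mapsto\gamma f(g\bar x)$ is over $C$ and satisfies (1) and (2) on $F$. Now apply compactness. For the last statement, take $B=\acl(\emptyset)$.
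\end{proof}

Until the end of Section~\ref{s:abs} we fix a closed set $C$ and a pseudo-Siggers operation $s\in\cl:=\cl_C$. Types, conjugates, rank, and independence (written $\ind$) are taken over $C$.

\begin{definition}
A \emph{domain} is a quotient of a non-empty subalgebra of a finite power of the algebra $(A;\cl)$. We write $R\le D$ if $R$ is a subalgebra of $D$.
\end{definition}

Subalgebras and congruences are $\Gamma_C$-invariant. So a domain is a finite union of types in $A^{\rm eq}$, and it has finitely many subalgebras and congruences. Finite products of domains are domains. By Lemma~\ref{l:types}, every type contained in a domain is a subalgebra. Relations that are pp-definable from subalgebras are subalgebras.

\begin{lemma}\label{l:generic}
Let $D,E$ be domains, let $R\le D\times E$, and let $q\subseteq E$ be a type. Then the set of $a\in D$ such that $(a,b)\in R$ for some, equivalently every, $b\in q$ with $a\ind b$ is a subalgebra.
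\end{lemma}

\begin{proof}
Let $n$ exceed the rank of $D$. The set is defined by saying that there are independent $b_1,\dots,b_n\in q$ with $(a,b_i)\in R$ for all $i$, because $a$ is independent from one of the $b_i$. This is a pp-definition, since the independent tuples in $q^n$ form a type.
\end{proof}

\begin{lemma}\label{l:coordinates}
Every atom has the form $\acl(v)$ where $\tp(v/C)$ is a domain.
\end{lemma}

\begin{proof}
Let $\alpha\subseteq\acl(a)$ be the atom, and let $v$ be the canonical base of $\tp(a/\alpha)$. Then $\acl(v)=\alpha$. A long finite Morley sequence $\bar b$ in $\tp(a/v)$ has a stationary type over $v$, and $v=h(\bar b)$ for a $\emptyset$-definable $h$. Choose $\bar b$ independent from $C$ over $v$, and let $\bar b'$ realise the same type over $v$, independently from $C\bar b$. Put $Q:=\tp(\bar b/C)$ and $O:=\tp(\bar b,\bar b'/C)$. By stationarity, the kernel of $h$ on $Q$ is $O\circ O^{-1}$. So it is a congruence of $Q$, and the quotient is $\tp(v/C)$.
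\end{proof}

\subsection{Making tuples independent}

\begin{proposition}\label{p:convex}
Let $R\le D_1\times\dots\times D_n$ be non-empty. Consider a set of conditions $x_i\ind x_j$, in each of which $D_j$ is a single type. If each condition holds for some tuple in $R$, then some tuple in $R$ satisfies all of them.
\end{proposition}

Before the proof we note a consequence. Apply the proposition to relations of the form $\{(f(a_1,b_1),\dots,f(a_n,b_n)):f\in\cl\text{ binary}\}$, where each single condition is satisfied by a projection. Compactness then gives the following.

\begin{corollary}\label{c:e}
There is a binary $e\in\cl$ with the following property. If $q,q'$ are types contained in domains, $a,b\in q$, $a',b'\in q'$, and $a\ind a'$, then $e(a,b)\ind e(a',b')$ and $e(b,a)\ind e(b',a')$.
\end{corollary}

\begin{proof}[Proof of Proposition~\ref{p:convex}]
\emph{Case 1: all domains occurring in the conditions are types of rank one.} On such elements dependence is an equivalence relation, denoted $\sim$. Each condition defines a type, and hence a subalgebra. By induction it therefore suffices to treat two conditions. Suppose that $x\ind x'$ holds for $u\in R$, that $y\ind y'$ holds for $u'\in R$, and that no tuple satisfies both.

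Add a coordinate $x''$, and require $(x'',x')$ to have the type that $(x,x')$ has in $u'$. This forces $x''\sim x'$, and we can extend $u'$ by $x''=x$. Replace $x'$ by $x''$, and treat $y'$ in the same way using $u$. We obtain a subalgebra $\phi(x,x',y,y')$ which implies $x\sim x'\vee y\sim y'$. It has a tuple with $x\ind x'$ and $y=y'$, and a tuple with $x=x'$ and $y\ind y'$. Exchanging $y$ and $y'$ if necessary, we may assume that the latter satisfies $x\ind y$. Define
\[
\psi(x,x',z,z'):\Longleftrightarrow\exists y,y',y''\,\big(\phi(x,x',y,y')\wedge\phi(z,z',y,y'')\wedge y'\ind y''\big).
\]
This implies $x\sim x'\vee z\sim z'$. Gluing our two tuples independently over $y$ shows that $\psi$ contains $(a,a,b,c)$ for all independent $a,b,c$ in the type $q$ of $x$. By symmetry, it also contains $(b,c,a,a)$.

Let $I$ be an infinite independent subset of $q$, and let $f\in\cl$ be $n$-ary. A \emph{$J$-pair} is a pair of tuples in $I^n$ that differ exactly in the coordinates from $J\subseteq[n]$. Call $J$ \emph{null for $f$} if $f(\bar a)\sim f(\bar b)$ for all $J$-pairs $(\bar a,\bar b)$ whose entries avoid some fixed finite set. We make three observations.
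\begin{itemize}
\item The set $[n]$ is not null, since $f$ preserves independence.
\item Null sets are closed under subsets and finite unions. Indeed, if $J''\subseteq J\cup J'$, then the tuples of a $J''$-pair are joined by two $J$-pairs followed by two $J'$-pairs, using fresh intermediate entries.
\item For each $J$, either $J$ or $[n]\setminus J$ is null. To see this, take a $J$-pair and an $([n]\setminus J)$-pair with no common entries, and use that $f$ preserves $\psi$.
\end{itemize}
Hence there is a $j$ such that all subsets of $[6]\setminus\{j\}$ are null for $s$. Then $[3]\setminus\{\mu(j)\}$ is null for $s^\mu$, and $[3]\setminus\{\mu'(j)\}$ is null for $s^{\mu'}$. These two operations have the same null sets, so $[3]$ is null for both, a contradiction.

\emph{Case 2: the general case.} By Case 1, there is an operation $e$ as in Corollary~\ref{c:e} for types of rank one. For each $x_j$ on the right of a condition, take generators as in Lemma~\ref{l:coordinates} for the minimal atoms of $\acl(Cx_j)$ that are not contained in $C$. Add them as new coordinates, tied to $x_j$ by a complete type. By Lemma~\ref{l:atoms}(3), we may thus assume that each $D_j$ has rank one.

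Let $u,u'\in R$. It suffices to find a tuple satisfying all conditions that hold for $u$ or for $u'$. Choose $g$ for $u$ and $g'$ for $u'$ independently at random as in Lemma~\ref{l:spread}, and consider $w:=e(gu,g'u')\in R$. Suppose that $u_i\ind u_j$, and condition on $g'$ and $gu_i$. This determines $w_i$, and only boundedly many elements of $D_j$ depend on $w_i$. Each of them has boundedly many preimages under $v\mapsto e(v,g'u'_j)$, since these preimages are pairwise dependent. So $w_i\ind w_j$ fails with probability $O(1/N)$. The same applies to the conditions that hold for $u'$, and we take $N$ large.
\end{proof}

Our hypothesis on $\fa$ concerns all polymorphisms, and $\cl$ contains only the clean ones. We next check that this does not produce linear equations. Recall that an algebra $E$ is \emph{abelian} if the diagonal is a class of a congruence of $E^2$. It is \emph{simple} if it has exactly two congruences.

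\begin{lemma}\label{l:noabelian}
No domain is finite, simple, and abelian.
\end{lemma}

\begin{proof}
We first show that for each atom $\alpha\subseteq C$ there is a binary $e_\alpha\in\cl$ such that $\alpha\subseteq\acl(e_\alpha(x,y))$ implies both $\alpha\subseteq\acl(x)$ and $\alpha\subseteq\acl(y)$. Work over $\alpha_*$, and write $\alpha=\acl(v)$ as in Lemma~\ref{l:coordinates}. Whenever $\alpha\not\subseteq\acl(x)$ or $\alpha\not\subseteq\acl(y)$, a projection $f$ satisfies the condition that $f(x,y)$ is independent from $f(v,v)$ over $\alpha_*$. By Proposition~\ref{p:convex} and compactness, some $f\in\cl_{\alpha_*}$ satisfies all these conditions. Lemma~\ref{l:transfer} with $B=\alpha$ turns $f$ into the required $e_\alpha$.

Now suppose that $E=D/\theta$ is finite, simple, and abelian, with $D\le A^m$. Since $C$ is closed, the types in $E$ are singletons. So $E$ is idempotent and $s$ satisfies the Siggers identity on it. By the theorem of Hobby and McKenzie~\cite{HM} (see also~\cite{BKS}), $E$ is polynomially equivalent to a module. This module is simple, so its additive group is a vector space over some $\mathbb Z_p$. Pick $a,b\in D$ in different classes, and take the class of $a$ as zero.

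Let $\alpha_1,\dots,\alpha_l$ be the atoms of $C$. Put $h_0(x,z):=x$ and $h_i(x,z):=e_{\alpha_i}(h_{i-1}(x,z),z)$. On $E$, the operation $e_{\alpha_i}$ has the form $\lambda x+(1-\lambda)y$. So, exchanging its arguments if necessary, we can ensure inductively that the class of $h_i(b,a)$ is non-zero.

Let $f$ be any polymorphism over $C$. Then $h_l(f(\bar x),z)$ is clean: if $\alpha_i\not\subseteq\acl(z)$, then $\alpha_i$ is absent after step $i$, and no later step creates it. Hence this operation acts affinely on $E$. So Lemma~\ref{l:criterion} applies to the map $\varphi$ that sends $x$ to the class of $h_l(x,a)$ if $h_l(x,a)\in D$, and to $0$ otherwise. Thus $\fa$ pp-constructs $\lin_p$, a contradiction.
\end{proof}

\section{Absorption}\label{s:abs}

A non-empty $U\le D$ is \emph{$t$-absorbing}, for $t\in\cl$, if the value of $t$ lies in $U$ whenever all arguments lie in $D$ and all but at most one lie in $U$. A domain is \emph{reduced} if no proper subalgebra is $t$-absorbing for a binary $t$. Quotients of reduced domains are reduced.

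If $t$ is ternary, then finitely many pairwise intersecting $t$-absorbing subalgebras have a common element. This \emph{Helly property} follows by induction, applying $t$ to three elements each of which lies in all subalgebras except a different one.

\subsection{Centres}

\begin{definition}
Let $E$ be reduced, and let $S\le D\times E$ project onto $D$. We say that $a$ and $b$ are \emph{adjacent} if $(a,b)\in S$. If the set
\[
Z:=\{a\in D: a\text{ is adjacent to every }b\in E\text{ with }a\ind b\}
\]
is non-empty, we call it a \emph{centre} of $D$.
\end{definition}

Centres are subalgebras by Lemma~\ref{l:generic}. For $a\in D$, let $N(a)$ be the union of the types of the neighbours of $a$. This is a non-empty subalgebra of $E$, and equals $E$ if $a\in Z$. For each $P\le E$, the set $\{a:P\subseteq N(a)\}$ is a subalgebra.

\begin{lemma}\label{l:upgrade}
If $N(a)=E$ and $c\in Z$, then $e(a,c),e(c,a)\in Z$.
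\end{lemma}

\begin{proof}
Let $q\subseteq E$ be a type. Choose a neighbour $b\in q$ of $a$, and independent neighbours $b_1,b_2,\ldots\in q$ of $c$. The elements $e(b,b_i)\in q$ are adjacent to $e(a,c)$. They are pairwise independent by Corollary~\ref{c:e}, and hence independent. So one of them is independent from $e(a,c)$. The argument for $e(c,a)$ is the same.
\end{proof}

\begin{lemma}\label{l:rows}
Let $E$ be reduced, and let $P$ be a proper non-empty subalgebra. There are independent tuples $\rho_1,\dots,\rho_6\in E^6$ with $\rho_j(j)\in P$ and $s(\rho_j)\notin P$ for all $j$.
\end{lemma}

\begin{proof}
Call $j$ \emph{safe} for $f\in\cl$ if there is a finite set $F$ such that $f(\rho)\in P$ for all tuples $\rho$ from $E$ with $\rho\ind F$ and $\rho(j)\in P$. If no $j$ is safe for $s$, we can choose the $\rho_j$ successively. So suppose that $j$ is safe for $s$. Then $\mu(j)$ is safe for $s^\mu$, and $\mu'(j)$ is safe for $s^{\mu'}$ and hence for $s^\mu$. Identifying variables, we get a binary $t\in\cl$ for which both coordinates are safe, witnessed by some $F$. Every finite subset of $E$ has a conjugate that is independent from $F$. By compactness, $P$ is absorbing for some binary operation, a contradiction.
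\end{proof}

\begin{proposition}\label{p:centre}
There is a ternary $m\in\cl$ such that every centre of every domain is $m$-absorbing.
\end{proposition}

\begin{proof}
By compactness it suffices to treat finitely many centres. We consider subalgebras $R$ of products in which each factor is a domain equipped with one of these centres. Call $R$ \emph{$n$-essential} if it has $n$ coordinates, no tuple of $R$ is central in all of them, and for each $i$ some \emph{witness} $u_i\in R$ is central in all coordinates except $i$. By Lemma~\ref{l:upgrade}, applied to $e(u_i,u_j)$,
\begin{equation}\label{e:one}
\text{at most one $i$ is such that $N(u_i(i))$ is the whole neighbouring domain.}
\end{equation}

Suppose that $R$ has the same property with $n$ blocks of coordinates in place of $n$ coordinates. Then we can obtain an $n$-essential relation from it as follows. Let $i$ lie in a block with several coordinates. If some tuple is central outside $i$, restrict the other coordinates of this block to their centres and project them out. Otherwise, project out $i$. Repeat until all blocks are singletons.

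In particular, if there is no $n$-essential relation, then all our centres are $t$-absorbing for some $n$-ary $t$. To see this, take finitely many $n$-tuples, each from one of the domains and with at most one non-central entry. Let $R$ consist of the lists of values of the $n$-ary $f\in\cl$ on them, and sort the coordinates into blocks by the position of the exceptional entry. The projections are witnesses for the blocks. So some $f$ has only central values on these tuples, and compactness applies. It remains to exclude $3$-essential relations.

\emph{Step 1: for some $n\geq3$ there is no $n$-essential relation.} Suppose otherwise. Restricting a coordinate to its centre and projecting it out preserves essentiality. So by the pigeonhole principle there are a centre $Z\le D$, given by $S\le D\times E$, and a subalgebra $P\le E$ with the following property: for all $n$, some $n$-essential $R\le D^n$ has witnesses with $N(u_i(i))=P$ for all $i$. Choose $P$ maximal. By~\eqref{e:one}, $P\neq E$.

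Take such a relation with $6n$ coordinates, and split them into blocks of size six. Consider one block, say $[6]$, and take $\rho_1,\dots,\rho_6$ from Lemma~\ref{l:rows}. Replace $u_i$ by a conjugate such that $u_i(i)$ is adjacent to $\rho_i(i)$, and such that $u_i$ is independent from all the $\rho_j$ over $\rho_i(i)$. For $j\in[6]\setminus\{i\}$, the entry $u_i(j)$ is central and independent from $\rho_j(i)$, so it is adjacent to $\rho_j(i)$. Put $v:=s(u_1,\dots,u_6)$. Then $v$ is central outside the block. For $j\in[6]$, the set $N(v(j))$ contains $P$ and also $s(\rho_j)\notin P$.

Do this for every block, and intersect $R$ with the resulting conditions $N(x_j)\supseteq N(v(j))$. The tuples $v$ satisfy all these conditions, so they are witnesses for the blocks. Reducing the blocks to singletons gives an $n$-essential relation in which $N(a)\supsetneq P$ for every entry $a$ of every tuple. Since $n$ was arbitrary, the pigeonhole principle contradicts the maximality of $P$.

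\emph{Step 2: if $n\ge4$ and there is no $n$-essential relation, then there is no $(n-1)$-essential one.} Let $t$ be $n$-ary such that all our centres are $t$-absorbing, and suppose that $R$ is $(n-1)$-essential. Let $E$ be the neighbouring domain for coordinate $1$, and choose the witnesses so that $P:=N(u_1(1))$ is maximal. Let $y\in P$ and $y_2,\dots,y_{n-1}\in E$. After conjugating each witness separately, $u_1(1)$ is adjacent to $y$, and $u_i(1)$ is adjacent to $y_i$ for $i\ge2$.

The tuple $v:=t(u_1,u_1,u_2,\dots,u_{n-1})$ is central outside coordinate $1$, and $N(v(1))\supseteq P$. By maximality $N(v(1))=P$, so $t(y,y,y_2,\dots,y_{n-1})\in P$. In the same way, $t(y_2,\dots,y_{n-1},y,y)\in P$. Since $n\geq4$, it follows that $P$ is absorbing for the binary operation $t(x,x,z,\dots,z)$. As $E$ is reduced, $P=E$. The same argument applies to coordinate $2$, which contradicts~\eqref{e:one}.
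\end{proof}

\subsection{Domains without absorption}
A relation is \emph{subdirect} if it projects onto each factor, and \emph{generic} if it contains all independent tuples of the product. A binary subdirect relation is \emph{linked} if it is connected as a bipartite graph.

\begin{lemma}\label{l:linked}
Let $D,D'$ be reduced domains without proper centres. Then every linked subdirect $S\le D\times D'$ is generic.
\end{lemma}

\begin{proof}
Suppose that $S$ is not generic. Since $D^2$ has finitely many types, some relational power of $S\circ S^{-1}$ equals $D^2$. Replacing $S$ by a suitable power of $S\circ S^{-1}$ and $D'$ by $D$ if necessary, we may assume that $S\circ S^{-1}$ is generic while $S$ is not. Let $Q_k\le D^k$ consist of the tuples with a common neighbour.

Suppose first that all $Q_k$ are generic. Take a long independent tuple containing many realisations of each type in $D$. A common neighbour of its entries is independent from one realisation of each type, so it lies in the centre of $D'$ given by $S^{-1}$. This centre is proper because $S$ is not generic, a contradiction.

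So let $k\ge3$ be least such that $Q_k$ is not generic. Then $Q_k$ contains every tuple that arises from an independent $(k-1)$-tuple by repeating an entry. We claim that it also contains every independent tuple whose first two entries have the same type $q$.

If all entries have type $q$, apply $e$ to $(a_1,a_1,a_2,\dots,a_{k-1})$ and $(a_1,a_2,a_2,\dots,a_{k-1})$, for independent $a_i\in q$. By Corollary~\ref{c:e} the result is pairwise independent, and hence independent. We now change the types in the positions $i\geq3$ one at a time. Fix the current types in the positions other than $i$. Let $U$ be the set of $x\in D$ such that $Q_k$ contains the independent tuples with these types and with $x$ in position $i$. It is non-empty by induction, and a subalgebra by Lemma~\ref{l:generic}. Let $x\in U$ and $x'\in D$. Take independent realisations $w_1,w_2,\dots$ of the types in the other positions, independent from $xx'$. Let $w'_l$ be $w_l$ with its second entry replaced by its first. Then $Q_k$ contains $w_l$ completed by $x$, and $w'_l$ completed by $x'$. By Corollary~\ref{c:e}, all entries of all the tuples $e(w_l,w'_l)$ are independent. One of these tuples is independent from $e(x,x')$, so $e(x,x')\in U$. Likewise $e(x',x)\in U$. Since $D$ is reduced, $U=D$, which proves the claim.

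Let $q_1,\dots,q_k$ be the types of the entries of an independent tuple outside $Q_k$. Let $S'(x,y)$ hold if $(w,x,y)\in Q_k$ for an independent $w\in q_1\times\dots\times q_{k-2}$ with $w\ind xy$. This is a symmetric subalgebra of $D^2$. By the claim and the symmetry of $Q_k$, it contains all independent pairs with $x\in q_1$. So it projects onto $D$, and it defines a centre that contains $q_1$ but not $q_{k-1}$, a contradiction.
\end{proof}

A subdirect relation between two simple domains is either linked or the graph of a bijection, because its connected components induce a congruence on each side.

\begin{proposition}\label{p:full}
Let $E_1,\dots,E_n$ be simple reduced domains without proper centres, each containing at least two types. Let $R\le E_1\times\dots\times E_n$ be subdirect, and suppose that no binary projection of $R$ is a bijection. Then $R$ meets $q_1\times\dots\times q_n$ for all types $q_i\subseteq E_i$.
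\end{proposition}

\begin{proof}
Take a counterexample with $n$ least. By Lemma~\ref{l:linked}, $n\ge3$. A \emph{slice} of $R$ is obtained by restricting all but two coordinates to single types and projecting onto the remaining two. By minimality, slices are subdirect. So each slice is generic or a bijection.

Consider the $n$-dimensional array that records which products $q_1\times\dots\times q_n$ meet $R$. Each of its axis-parallel planes is either full or a permutation matrix. So the axis-parallel lines in a given plane are either all full or all not full. Any two axis-parallel lines are connected by a chain of such planes, and some line is not full. Hence no plane is full, and all slices are bijections.

Each binary projection of $R$ is therefore a finite union of bijections. It is also generic, so all $E_i$ are finite, and their types are singletons. Fixing the coordinates $4,\dots,n$ gives $T\le E_1\times E_2\times E_3$ in which any two entries can be chosen freely and determine the third. Relate $(x,x')$ and $(y,y')$ in $E_1^2$ if
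\[
\exists u,u',v,v'\,\big(T(x,u,v)\wedge T(x',u',v)\wedge T(y,u,v')\wedge T(y',u',v')\big).
\]
This relation is reflexive and symmetric. It relates any two diagonal pairs, and never relates a diagonal pair to a non-diagonal one. Its transitive closure shows that $E_1$ is abelian, contrary to Lemma~\ref{l:noabelian}.
\end{proof}

\section{Local consistency}\label{s:consistency}

\begin{definition}
An \emph{instance over} a closed set $C$ consists of a finite structure $\fx$ in the signature of $\fa$ and, for each $x\in X$, a non-empty subalgebra $D_x$ of $(A;\cl_C)$. Its \emph{rank} is the largest rank over $C$ of an element of some $D_x$. It has \emph{height at most $h$} if each $D_x$ is contained in $A_{B_x}$ for a closed $B_x\subseteq C$ of rank at most $h$.

A \emph{solution on} $K\subseteq X$ is a homomorphism $a$ from the substructure on $K$ to $\fa$ with $a(x)\in D_x$ for all $x\in K$. A \emph{$k$-tree} is a finite tree whose nodes $t$ are labelled by sets $K_t\subseteq X$ of size at most $k$. A \emph{solution} of it is a family of solutions $a_t$ on $K_t$ such that $a_t$ and $a_{t'}$ agree on $K_t\cap K_{t'}$ for adjacent $t,t'$. The instance is \emph{$k$-consistent} if every $k$-tree has a solution.
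\end{definition}

By Lemma~\ref{l:atoms}(2), there are finitely many closed sets of rank at most $h$ up to automorphisms of $\fa$. The elements of $A_B$ are independent from $C$ over $B$. So in an instance of height at most $h$, each $D_x$ contains at most $N(h)$ types, where $N(h)$ \emph{does not depend on $C$}.

Fix a $k$-consistent instance with $k\geq3$. For $|K|\le k$, let $P_K$ be the set of solutions on $K$ that extend to every $k$-tree from every node labelled $K$. There are finitely many types, and trees can be joined at equally labelled nodes. So $P_K$ is the projection of the solution set of a single $k$-tree, and is a non-empty subalgebra. Attaching a leaf shows that $P_L$ projects onto $P_K$ for $K\subseteq L$. Consequently, every $k$-tree has solutions with $a_t\in P_{K_t}$ for all $t$, and any one $a_t\in P_{K_t}$ can be prescribed. We abbreviate $P_{\{x,y\}}$ by $P_{xy}$, and similarly for one or three variables. Adding $x$ and $y$ to all labels gives the following.

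\begin{lemma}\label{l:pebble}
For every $a\in P_{xy}$, every $(k-2)$-tree has a solution that agrees with $a$ on all occurrences of $x$ and $y$.
\end{lemma}

An instance is \emph{tidy} if $D_x=P_x$ and $D_x$ is reduced for all $x$. Every $k$-consistent instance can be made tidy, keeping $k$-consistency, by shrinking its domains. Indeed, we may replace each $D_x$ by $P_x$. Suppose then that $U\le D_x$ is $t$-absorbing for a binary $t$. In a $k$-tree, each single occurrence of $x$ takes a value in $U$ in some solution. Combining these solutions with $t$ puts all occurrences in $U$. So we may replace $D_x$ by $U$, and we repeat both steps until nothing changes.

Suppose that simple quotients $\pi_x\colon D_x\to E_x$ have been chosen for some variables of a tidy instance. Write $x\approx y$ if $x=y$ or if $P_{xy}$ induces a bijection between $E_x$ and $E_y$. Since $P_{xyz}$ projects onto the three binary relations, $\approx$ is an equivalence relation and these bijections are closed under composition.

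\subsection{Shrinking the domains}
Call a domain \emph{ripe} if it is a singleton, or has a quotient that is a single non-algebraic type. Non-empty subalgebras of ripe domains are ripe.

\begin{proposition}\label{p:shrink}
Let $k\ge7$. Suppose that in a $k$-consistent instance, each unripe $D_x$ contains at most $N$ types. Then the domains can be shrunk so that the instance is $(k-4)$-consistent and each unripe $D_x$ contains fewer than $N$ types.
\end{proposition}

\begin{proof}
Make the instance tidy, and take $m$ from Proposition~\ref{p:centre}. We choose $m$-absorbing subalgebras $U_z\le D_z$ one variable at a time, such that $P_{xy}$ meets $U_x\times U_y$ for all $x\neq y$ treated so far. Let $z$ be the next variable. The images in $D_z$ of the earlier $U_x$ under $P_{xz}$ are $m$-absorbing. They intersect pairwise, since $P_{xyz}$ projects onto $P_{xy}$. By the Helly property, their intersection is non-empty. Inside it, choose an $m$-absorbing $U_z\le D_z$, which we take to be proper whenever $D_z$ has a proper $m$-absorbing subalgebra.

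Consider a $(k-2)$-tree. For each occurrence of a variable $x$, the solutions that give it a value in $U_x$ form an $m$-absorbing subalgebra of the set of all solutions. These subalgebras intersect pairwise by Lemma~\ref{l:pebble}, so they have a common element. Hence the instance with the domains $U_x$ is $(k-2)$-consistent. Make it tidy again; from now on $D_x$ and $P_K$ refer to this instance.

Let $Y$ be the set of $x$ such that $D_x$ is still unripe and contains $N$ types. For $x\in Y$ the domain has not changed, so it has no proper $m$-absorbing subalgebra. Choose a simple quotient $\pi_x\colon D_x\to E_x$. Then $E_x$ is reduced and has no proper centre. It contains at least two types, because $D_x$ is unripe. Choose types $q_x\subseteq E_x$ that correspond to each other under the bijections for $\approx$.

Consider a $(k-4)$-tree. Evaluating its solutions at the occurrences of variables $x\in Y$, and applying $\pi_x$, gives a subdirect relation $R$. By Lemma~\ref{l:pebble}, the projection of $R$ onto an occurrence of $x$ and an occurrence of $y$ contains the relation induced by $P_{xy}$, which is the identity if $x=y$. So if this projection is a bijection, then $x\approx y$ and the bijection maps $q_x$ to $q_y$. Keep one coordinate from each class of coordinates connected by bijections, and apply Proposition~\ref{p:full}. We obtain a solution in which all occurrences of each $x\in Y$ lie in $\pi_x^{-1}(q_x)$. Thus we may replace $D_x$ by the proper subalgebra $\pi_x^{-1}(q_x)$ for all $x\in Y$ at once.
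\end{proof}

\subsection{Adding parameters}

\begin{proposition}\label{p:rank}
Let $k\ge3$. Consider an $(r+1)k$-consistent instance over $C$ of rank at most $\rho$, where $\rho\geq1$, and of height at most $h$, all of whose domains are ripe. Then there are a closed $C'\supseteq C$ and a $k$-consistent instance over $C'$, with the same structure $\fx$, which has rank at most $\rho-1$ and height at most $h+r^3$.
\end{proposition}

\begin{proof}
Make the instance tidy. Types and independence are over $C$ unless stated otherwise. For each $x$ with $|D_x|>1$, choose a simple quotient $\pi_x\colon D_x\to E_x$ that is a single non-algebraic type. Let $\Omega$ be a set of representatives for $\approx$. If $a$ is a solution on a set containing $\omega\in\Omega$, write $\pi_\omega(a)$ for $\pi_\omega(a(\omega))$. The domains $E_\omega$ have no proper non-empty subalgebras. So by Lemma~\ref{l:linked}, for distinct $\omega,\omega'\in\Omega$ there is an $a\in P_{\omega\omega'}$ with $\pi_\omega(a)\ind\pi_{\omega'}(a)$.

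Call $\omega\in\Omega$ \emph{attached} to $x$ if $a(x)$ and $\pi_\omega(a)$ are dependent for all $a\in P_{x\omega}$. At most $r$ elements are attached to $x$. Otherwise, apply Proposition~\ref{p:convex} to $P_K$, where $K$ consists of $x$ and $r+1$ attached elements. This gives $a\in P_K$ such that $a(x)$ shares an atom not contained in $C$ with each of $r+1$ independent elements, whereas $\acl(a(x))$ has at most $r$ atoms.

Choose independent $b_\omega\in E_\omega$ for $\omega\in\Omega$, and let $C'$ be the closure of $C$ and these elements. If $x\approx\omega$, let $b_x\in E_x\cap C'$ be the image of $b_\omega$ under the bijection; note that $\omega$ is then attached to $x$. Let $B'_x$ be the closure of $B_x$ and of those atoms of the sets $\acl(Cb_\omega)$, for $\omega$ attached to $x$, that are not contained in $C$. There are at most $r^2$ such atoms, so $B'_x$ has rank at most $h+r^3$. Put $D'_x:=D_x$ if $D_x$ is a singleton, and otherwise
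\[
D'_x:=\{a\in D_x:\ \pi_x(a)=b_x\text{ and }\acl(a)\cap C'\subseteq B'_x\}.
\]
This is preserved by $\cl_{C'}$. Its elements have rank at most $\rho-1$ over $C'$, since they define the non-algebraic element $b_x$ over $C$. It remains to solve every $k$-tree in the new domains; this also shows that they are non-empty.

For $K\subseteq X$, let $\Omega(K)$ be the set of $\omega$ attached to an element of $K$, and let $b_K:=(b_\omega)_{\omega\in\Omega(K)}$. Given a $k$-tree, enlarge each label $K_t$ to $K_t^+:=K_t\cup\Omega(K_t)$. The solutions $(a_t)$ of the resulting $(r+1)k$-tree with $a_t\in P_{K_t^+}$ form a subdirect subalgebra of $\prod_tP_{K_t^+}$. By Proposition~\ref{p:convex}, there is one such that for every node $t$
\begin{itemize}
\item the entries of $\pi(a_t):=(\pi_\omega(a_t))_{\omega\in\Omega(K_t)}$ are independent, and
\item $a_t(x)\ind\pi_\omega(a_t)$ whenever $x\in K_t$ and $\omega\in\Omega(K_t)$ is not attached to $x$.
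\end{itemize}
Root the tree. Starting at the root, we construct maps $c_t\colon K_t\to A$ which agree along the edges and satisfy
\begin{enumerate}
\item[(a)] $\tp(c_t,b_{K_t})=\tp(a_t|_{K_t},\pi(a_t))$, and
\item[(b)] $c_t(x)\ind b_\omega$ whenever $x\in K_t$ and $\omega\in\Omega$ is not attached to $x$.
\end{enumerate}
Let $t'$ be a child of $t$, and put $K:=K_t\cap K_{t'}$; if $t'$ is the root, put $K:=\emptyset$. We claim that
\[
\tp(c_t|_K,b_{K_{t'}})=\tp(a_{t'}|_K,\pi(a_{t'})).
\]
Since $a_t$ and $a_{t'}$ agree on $K\cup\Omega(K)$, this holds by (a) if we keep only the entries indexed by $K$ and $\Omega(K)$. On both sides, the remaining entries are independent realisations of the types $E_\omega$. By total triviality, they are jointly independent from the entries that we kept. So the claim follows from stationarity.

Hence $c_t|_K$ extends to a map $c_{t'}$ satisfying (a). Choose it independent from $C'$ over $C$, $c_t|_K$, and $b_{K_{t'}}$. For $\omega\in\Omega(K_{t'})$, condition (b) follows from (a). Any other $b_\omega$ is independent from $(c_t|_K,b_{K_{t'}})$ by total triviality, and hence from $c_{t'}$. This completes the construction.

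By (a), $c_t$ is a solution on $K_t$, and $\pi_x(c_t(x))=b_x$ whenever $|D_x|>1$. By Lemma~\ref{l:atoms}(1), an atom of $\acl(c_t(x))\cap C'$ is contained either in $C$, and then in $B_x$, or in some $\acl(Cb_\omega)$. In the second case, if it is not contained in $C$, then $\omega$ is attached to $x$ by (b). So $c_t(x)\in D'_x$.
\end{proof}

\subsection{Bounded width}

\begin{theorem}\label{thm:width}
For all $\rho$ and $h$ there is a $k$ such that every $k$-consistent instance of rank at most $\rho$ and height at most $h$, over any closed set, has a solution on all of $X$.
\end{theorem}

\begin{proof}
We use induction on $\rho$. Applying Proposition~\ref{p:shrink} at most $N(h)$ times makes all domains ripe, and lowers the level of consistency by at most $4N(h)$. If $\rho=0$, then ripe domains are singletons. If the remaining level of consistency is at least the largest arity in the signature, these singletons form a solution. If $\rho\geq1$, let $k'\geq3$ be given by the induction hypothesis for $\rho-1$ and $h+r^3$. By Proposition~\ref{p:rank}, we may take $k:=(r+1)k'+4N(h)$.
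\end{proof}

We now drop the standing assumptions on $\fa$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implications (1) $\Rightarrow$ (2) $\Rightarrow$ (3) are clear, and (3) $\Rightarrow$ (4) is Fact~\ref{f:fpc}. Assume (4), and let $\fa$ be the model-complete core of $\fb$. It has the same CSP as $\fb$, it pp-constructs no $\lin_p$, and it is stable by Fact~\ref{f:core}. By Corollary~\ref{cor:lachlan}, it satisfies the assumptions of Sections~\ref{s:pol}--\ref{s:consistency}.

Take $k$ from Theorem~\ref{thm:width} for $\rho=r$ and $h=0$, and suppose that $\fx$ has a $k$-strategy to $\fa$. With $D_x:=A$ for all $x$, it is an instance over $\acl(\emptyset)$ of rank $r$ and height $0$. The strategy provides a solution for every $k$-tree. So $\fx$ has a homomorphism to $\fa$, and Fact~\ref{f:datalog} gives (1).
\end{proof}

\section{Conclusion}

Our results divide the stable $\omega$-categorical structures according to the geometry of their cores.

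\begin{theorem}
Let $\fb$ be a stable $\omega$-categorical structure with a finite relational signature, and let $\fa$ be its model-complete core.
\begin{enumerate}
\item If $\fa$ is not $\omega$-stable, then $\fb$ pp-constructs every finite structure, and $\csp(\fb)$ is NP-hard.
\item If $\fa$ is not in Lachlan's class, then $\fb$ pp-constructs some $\lin_p$, and $\csp(\fb)$ is not definable in fixed-point logic with counting.
\item If $\fb$ pp-constructs no $\lin_p$, then $\csp(\fb)$ is in Datalog.
\end{enumerate}
\end{theorem}

\begin{proof}
The core $\fa$ is stable by Fact~\ref{f:core}. Item (1) follows from Theorem~\ref{thm:omega} and Fact~\ref{f:siggers}, since pp-constructions give polynomial-time reductions~\cite{BOP}. Item (2) follows from Corollary~\ref{cor:lachlan} and Fact~\ref{f:fpc}, and item (3) from Theorem~\ref{thm:main}.
\end{proof}

We have not classified the stable CSPs in P. Item (1) reduces that problem to the $\omega$-stable case.

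\begin{question}
Let $\fb$ be $\omega$-stable and $\omega$-categorical with a finite relational signature. If $\fb$ does not pp-construct every finite structure, is $\csp(\fb)$ in P?
\end{question}

Finally, the counterexamples over $(\mathbb Q;<)$ have the strict order property. Among $\omega$-categorical structures, the absence of this property also passes to model-complete cores~\cite{BBM}.

\begin{question}
Does Theorem~\ref{thm:main} hold for the first-order reducts of finitely bounded homogeneous structures that do not have the strict order property?
\end{question}

\end{document}
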